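\documentclass[11pt,leqno]{article}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\pa}{\partial}
\newcommand{\st}{\mathsf t}
\newcommand{\sE}{\mathsf E}
\newcommand{\sS}{\mathsf S}
\newcommand{\sN}{\mathsf N}
\newcommand{\bg}{\mathbf g}
\newcommand{\bh}{\mathbf h}
\newcommand{\bW}{\mathbf W}
\newcommand{\bF}{\mathbf F}
\newcommand{\cR}{\mathcal R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fz}{\mathfrak z}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\ls}{\lesssim}

\title{Nonlinear stability of piston-driven detonations,\\ uniformly in the ZND limit}
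\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a piston-supported strong detonation of the reactive Navier--Stokes equations is nonlinearly stable, with basin of attraction and rate of decay independent of the viscosity. The hypotheses are Erpenbeck's spectral condition for the limiting ZND wave and Evans stability of the viscous profile of its Neumann shock. Neither the shock strength nor the heat release is assumed small. It follows that the viscous solutions converge, uniformly in time, to a global solution of the ZND piston problem. This carries Zumbrun's description of the ZND limit from eigenvalues to solutions. The main step is an estimate across the viscous layer and the reaction zone that loses no derivatives and holds at all frequencies at once.
\end{abstract}

\tableofcontents

\section{Introduction}

Consider a polytropic gas undergoing a one-step reaction. With mass coordinate $y$ and time $\st$, it obeys the reactive Navier--Stokes (rNS) equations
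\begin{equation}\label{rNS}
\begin{aligned}
\tau_\st-u_y&=0, &\quad e_\st+pu_y&=\eps(\kappa e_y/\tau)_y+\eps\mu u_y^2/\tau+q\phi(e)z,\\
u_\st+p_y&=\eps(\mu u_y/\tau)_y, & z_\st&=\eps(dz_y/\tau^2)_y-\phi(e)z .
\end{aligned}
\end{equation}
The unknown $U=(\tau,u,e,z)$ consists of specific volume, velocity, internal energy and reactant fraction. The pressure is $p=\Gamma e/\tau$ and the sound speed is $c=((1+\Gamma)p/\tau)^{1/2}$. The constants $\Gamma,\mu,\kappa,d$ are positive, and $q\ge0$ is the heat release. The ignition function $\phi$ is smooth, zero for $e\le e_i$ and positive for $e>e_i$. In terms of $W=(\tau,u,e+u^2/2,z)$ the system reads
\begin{equation}\label{cons}
W_\st+F(W)_y=\eps(B(W)W_y)_y+\mathcal G(W).
\end{equation}
At $\eps=0$ it becomes the Zeldovich--von Neumann--D\"oring (ZND) model.

In applications $\eps$ is very small, and since Erpenbeck \cite{Er} the stability of detonations has mostly been decided by computing normal modes of the ZND model. Zumbrun \cite{Z1} justified this at the level of spectrum. He showed that for small $\eps$ the nonstable eigenvalues of a viscous strong detonation come from two sources, the ZND wave and the viscous profile of its leading (Neumann) shock. Combined with the theorem of Texier and Zumbrun \cite{TZ}, this gives nonlinear stability for each fixed small $\eps$. However, no lower bound on the basin of attraction as $\eps\to0$ comes out of that argument. It therefore does not say whether a disturbance of fixed size dies out, or whether the ZND equations describe its evolution.

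We answer both questions for a detonation supported by a piston, which is the usual way of sustaining a strong (overdriven) wave. In the frame of an insulated piston moving at constant speed, \eqref{rNS} is posed on $y>0$ with
\begin{equation}\label{bc}
u=e_y=z_y=0\quad\text{at }y=0.
\end{equation}
By reflection, this is also the Cauchy problem on the line for a symmetric pair of diverging detonations. We find that \emph{the two spectral conditions of \cite{Z1} imply nonlinear stability uniformly in $\eps$, and convergence to ZND dynamics uniformly in time.}

\subsection{Assumptions}

Our assumptions on the profiles correspond to those of \cite{Z1}.

\medskip\noindent
(P1) There is a ZND traveling wave $U^0(y-s\st)$, $s>0$. It equals $U_+$ for $x>0$, has a shock at $x=0$ with $U^0(0^-)=U_*$, and tends exponentially to $U_-$ as $x\to-\infty$. Here $z_+=z_*=1$, $z_-=u_-=0$, $\tau_*<\tau_+$, $\tau_-<\tau_+$, and
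$$e_+<e_i<\inf_{x<0}e^0(x),\qquad c_+<s<\inf_{x<0}c(U^0(x)).$$

\noindent
(P2) Let $\hat U$ be the nonreacting viscous profile from $U_*$ to $U_+$, with $\eps=1$ and $\hat z\equiv1$. For small $\eps$ there are traveling waves $\bar U^\eps(y-s\st)$ of \eqref{rNS} such that $\bar U^\eps\to U^0$ in $C^1_{loc}(x<0)$, $\bar U^\eps(\eps\,\cdot)\to\hat U$ in $C^1_{loc}(\R)$, and, for some $\theta>0$ and every $j$,
\begin{align*}
|\pa_x^j(\bar U^\eps-U_+)|&\le C_j\eps^{-j}e^{-\theta x/\eps}&&(x\ge0),\\
|\pa_x^j(\bar U^\eps-U_-)|&\le C_j(e^{\theta x}+\eps^{-j}e^{\theta x/\eps})&&(x\le0).
\end{align*}

Profiles as in (P2) are constructed from (P1) in \cite{GS,W}. The bounds on higher derivatives come from the same construction, because the orbit lies on fast fibers over slow orbits of a smooth vector field.

Let $D_{ZND}$ be the Evans--Lopatinski determinant of $U^0$ and $D_{NS}$ the Evans function of $\hat U$; see Section \ref{s:det}. Both vanish at $\lambda=0$, by translation invariance. The spectral hypotheses are:

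\medskip\noindent
(S1) $D_{ZND}(\lambda)/\lambda\ne0$ for $\Re\lambda\ge0$.

\medskip\noindent
(S2) $D_{NS}(\lambda)/\lambda\ne0$ for $\Re\lambda\ge0$.

\begin{remark}\rm
By \cite{Z1}, a zero of either function in $\Re\lambda>0$ gives unstable eigenvalues of $\bar U^\eps$ for small $\eps$. Condition (S1) is proved for small heat release and for high overdrive in \cite{Z2}. Condition (S2) is proved for weak shocks in \cite{HuZ}, and for all sufficiently strong shocks in \cite{Hu} when, for example, $0<\Gamma<2$ and $2/3<\kappa/\mu\le9/5$. Numerical evidence for the intermediate range is in \cite{HLZ}. So there are detonations with arbitrarily strong shocks for which all our hypotheses are theorems.
\end{remark}

\subsection{Main results}

Fix a smooth $\zeta_0$ with $\zeta_0=0$ on $y\le1$ and $\zeta_0=1$ on $y\ge2$. We start with the front at distance $L$ from the piston:
\begin{equation}\label{data}
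U(0,y)=U_-+\zeta_0(y)\big(\bar U^\eps(y-L)-U_-\big)+v_0(y).
\end{equation}
The cutoff changes the profile by an amount exponentially small in $L$.

\begin{theorem}\label{main}
Assume (P1), (P2), (S1), (S2). There are positive constants $N,\beta,\theta_0,\delta_*,\eps_*,C$ with the following property. Let $0<\eps\le\eps_*$, let $v_0\in C_c^\infty((1,2L))$ vanish on the viscous layer $|y-L|\le\eps$, and suppose that
$$\delta_0:=L^N|v_0|_{C^N}+e^{-\theta_0L}\le\delta_* .$$
Then \eqref{rNS}, \eqref{bc}, \eqref{data} has a global smooth solution. There is a front location $\psi(\st)$, $\psi(0)=L$, such that for all $\st,y>0$
\begin{align}
|\psi'(\st)-s|+|u(\st,y)-\bar u^\eps(y-\psi(\st))|&\le C\delta_0(1+\st/L)^{-\beta},\label{m1}\\
|U(\st,y)-\bar U^\eps(y-\psi(\st))|&\le C\delta_0\min\big\{1,\,(1+\st/L)^{-\beta}(1+\psi(\st)/y)^{1/2}\big\}.\label{m2}
\end{align}
\end{theorem}

None of the constants depends on $\eps$. The factor $(1+\psi/y)^{1/2}$ allows for the entropy disturbance left near the piston, which is not damped at $\eps=0$.

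To compare solutions we use the front as a clock, putting $t=\psi(\st)/s$ and $\sigma=\psi'(\st)/s$.

\begin{corollary}\label{limit}
In Theorem \ref{main}, fix $L$ and a $v_0$ that vanishes near $y=L$. Then the ZND piston problem with the limiting data has a global solution $U^{ZND}$, Lipschitz on each side of a single shock, which satisfies \eqref{m1}--\eqref{m2} with $U^0$ in place of $\bar U^\eps$. For every $r>0$, as $\eps\to0$,
$$\sup_{t\ge L/s}\Big(|\sigma^\eps-\sigma^{ZND}|(t)+\sup_{r\le y/t\le1/r,\ |y-st|\ge r}|U^\eps-U^{ZND}|(t,y)\Big)\to0 .$$
\end{corollary}

Both results are deduced in Section \ref{s:end} from Propositions \ref{high}, \ref{point} and \ref{decay}.

\subsection{Discussion and open problems}

Nonlinear stability of viscous detonations at fixed $\eps$ is due to \cite{LRTZ,TZ}. The closest result we know on stability with an $\eps$-independent basin is that of Blochas and Rodrigues \cite{BR}, for Riemann shocks of scalar balance laws with exponentially stable end states. For systems, the relative entropy method gives uniform estimates near weak nonreacting shocks \cite{KV,EEK}. Inviscid limits near shocks are known on bounded time intervals by matched expansions \cite{GX,Ro,GMWZ}. For the inviscid ZND piston problem, global classical solutions were found by Lai \cite{La} under dissipativity conditions and by Zhang and Yu \cite{ZY} for small heat release. In Corollary \ref{limit} such conditions are replaced by the spectral ones. To our knowledge, neither uniform stability nor an all-time inviscid limit has been published for a detonation of \eqref{rNS}.

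The proof has two parts. First, we bound many derivatives along the scaling field $t\pa_t+y\pa_y$, allowing growth like $t^\alpha$, where $\alpha$ does not depend on the number of derivatives. This rests on Proposition \ref{front}, the only place where (S1) and (S2) are used. It treats variable coefficients at frequencies of order $1$, of order $1/\eps$ and everywhere between, and uses no matched expansion of the solution. Second, we prove decay of the undifferentiated perturbation by following sound between piston and front. Interpolation closes the argument. The zone next to the piston needs separate care, since the entropy there need not decay before times of order $1/\eps$.

Several tools are borrowed. Scaling fields with a growing top-order norm go back to Klainerman \cite{Kl}, and the reflection argument is classical for piston problems \cite{Li}. The estimate for $\tau_y$ is that of Kanel' \cite{Kan}, and the relaxation equation for $\tau$ is from Kazhikhov and Shelukhin \cite{KSh}. The correctors in Section \ref{s:front} are relatives of Kawashima's compensators \cite{Ka}.

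We do not treat a single detonation on the whole line. There the outgoing sound steepens into shocks at $\eps=0$ \cite{BW}, so the Lipschitz bounds used here cannot hold uniformly. With a piston, each round trip stretches the waves by the factor $(c_-+s)/(c_--s)$, and they do not break. For a related reason $v_0$ vanishes on the layer, since incompatible data would emit a second wave at once. Rough data, the sharp value of $\beta$, and several space dimensions are natural next questions.

\section{The stability determinants}\label{s:det}

We record the consequences of the hypotheses that we need. Write $A=dF-s$ and $E=d\mathcal G$. The matrix $A$ is semisimple, with eigenvalues $-s-c$, $-s$ (double) and $c-s$. Let $\pi_+$ be the spectral projection for $c-s$. Behind the shock this is the only \emph{incoming} mode, that is, the only one moving toward the front. Ahead of the shock all modes are incoming.

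Let $S(W)$ be the Hessian of $z^2/2$ minus the entropy. It is positive definite, $SA$ is symmetric, and $SB$ is symmetric and nonnegative \cite{KS}. We also use the conjugation lemma \cite[Lemma A.1]{Z1}: a linear ODE whose coefficients converge exponentially is reduced to its limiting equation by a change of unknown $I+O(e^{-\theta|x|})$, locally analytic in $\lambda$. The letter $\theta$ denotes small positive constants.

\subsection{Jump conditions}

Put $\bW=(\tau,u,e+u^2/2+qz)$. Let $U_0$ be $U_*$ or $U_-$, and let $\mathbf A_0$ be the Jacobian of $(-u,p,pu)$ with respect to $\bW$ at $U_0$, with $z$ frozen.

\begin{lemma}\label{RH}
Suppose $(\mathbf A_0-s)m=\dot s(\bW_0-\bW_+)$. Let $\dot p,\dot u$ be the variations of $p,u$ given by $m$, and put $\rho_\pm=\dot p\pm c_0\dot u$. Then $\rho_-=\mathfrak r\rho_+$ for a constant $|\mathfrak r|<1$, and $|m|+|\dot s|\le C|\rho_+|$. In particular $\pi_+(W_*)(W_+-W_*)\ne0$.
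\end{lemma}

\begin{proof}
These are the linearized jump conditions. Let $\Delta=\tau_+-\tau_0>0$. Mass and momentum give $\dot u+s\dot\tau=\dot s\Delta$ and $2s\dot u=\dot p-s^2\dot\tau$. The Hugoniot relation $e_0-e_+-q(1-z_0)=(p_0+p_+)\Delta/2$ gives
$$(\tau_0/\Gamma-\Delta/2)\dot p+(p_0/\Gamma+(p_0+p_+)/2)\dot\tau=0 .$$
The first coefficient is positive, since $p_0$ times it equals $e_++q(1-z_0)+p_+\Delta/2$. Hence $\dot u=b\dot p$ with $b>0$, and $\mathfrak r=(1-c_0b)/(1+c_0b)$. The other claims follow.
\end{proof}

\subsection{The Evans--Lopatinski determinant for (ZND)}

A superscript $0$ means evaluation along $U^0$. On $x<0$ consider $Y'=(E^0-\lambda)(A^0)^{-1}Y$, with $\Re\lambda\ge0$. By the conjugation lemma there is, locally in $\lambda$, a basis of solutions $Y_1,\dots,Y_4$. The first three are bounded with $\pi_+^0Y_j=O(e^{\theta x})$, and $Y_4=e^{-\lambda x/(c_--s)}(r_++O(e^{\theta x}))$, where $r_+$ is the incoming eigenvector at $U_-$. As in \cite{Er,Z1},
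$$D_{ZND}(\lambda)=\det\big(Y_1,Y_2,Y_3,\ \lambda(W_+-W_*)+A^0(W^0)'\big)\big|_{x=0^-}.$$

\begin{lemma}\label{lop}
Let $Y^0(\lambda,x)$ solve
$$Y'=(E^0-\lambda)(A^0)^{-1}Y+(W^0)',\qquad Y(0)=W_*-W_+ .$$
Under (S1), for each $H$ there are $R,\theta>0$ such that $|\pi_+^0Y^0|\ge\theta$ for $x\le-R$, $\Re\lambda\ge0$, $|\lambda|\le H$.
\end{lemma}

\begin{proof}
Use variation of constants, integrating the incoming mode from $-\infty$ and the others from $0$. This gives a bounded particular solution $Y^\sharp$, continuous in $\lambda$, with $\pi_+^0Y^\sharp=O(e^{\theta x})$. The function $\lambda Y^\sharp-A^0(W^0)'$ solves the homogeneous equation and has no $Y_4$ component. Therefore $D_{ZND}/\lambda=-\det(Y_1,Y_2,Y_3,Y^0-Y^\sharp)|_{0^-}$. So the $Y_4$ coefficient of $Y^0-Y^\sharp$ does not vanish. Finally, $|e^{-\lambda x/(c_--s)}|\ge1$.
\end{proof}

\subsection{The Evans function for the Neumann shock}

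Put $\hat Yw=A(\hat W)w-dB(\hat W)[w]\hat W'-B(\hat W)w'$. The Evans function is a Wronskian of the decaying solutions of the gas-dynamical part of $\lambda w+(\hat Yw)'=0$. Hypothesis (S2) implies two facts \cite{MaZ}. For $\Re\lambda\ge0$, $\lambda\ne0$, this equation has no nonzero decaying solution. The decaying solutions of $\hat Yw=0$ are the multiples of $\hat W'$. (The $z$-component decouples, and an energy estimate shows that it vanishes.) In both cases the limiting first-order systems are hyperbolic \cite{MaZ}, so solutions of polynomial growth decay.

Fix $\ell\in C_c^\infty(-1,1)$ with $\int\ell\hat\tau'\ne0$.

\begin{lemma}\label{layer}
Given $R\ge1$ and $\eta,h>0$, there are $R',C$ for which the following hold, with unmarked norms in $L^2(-R',R')$.

(i) If $\Re\lambda\ge0$, $|\lambda|\ge h$, $\chi\in\mathbb C$ and $\lambda w+(\hat Yw-g)'=s\chi\hat W'+f$, then
$$|w|_{L^2(-R,R)}\le\eta(|w'|+|\chi|)+C\big(|f|+|g|+|\textstyle\int\ell w_1|\big).$$

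(ii) For every $w$, $|w|_{L^2(-R,R)}\le\eta|w'|+C(|\hat Yw|+|\int\ell w_1|)$. Here $R',C$ do not depend on $h$.
\end{lemma}

\begin{proof}
Otherwise take $R'=C=n$ and normalize $|w_n|_{L^2(-R,R)}=1$. Then $w_n'$ and $\chi_n$ are bounded and the other terms tend to zero. A subsequence converges locally to $w\ne0$ with $w'\in L^2(\R)$ and $\int\ell w_1=0$. In case (i), $\lambda_n\to\infty$ would force $w=0$. So $\lambda_n\to\lambda\ne0$ along a subsequence, and $w-(s\chi/\lambda)\hat W'$ solves the eigenvalue equation and vanishes. In case (ii), $\hat Yw=0$. In both cases $w$ is a multiple of $\hat W'$, which contradicts $\int\ell w_1=0$.
\end{proof}

\section{The front estimate}\label{s:front}

In this section $(t,x)\in\R^2$, and a bar means evaluation along $\bar W=\bar W^\eps(x)$. Put
$$\omega=\jx^{-4}+\eps^{-1}\langle x/\eps\rangle^{-4},$$
so that $\int\omega\ls1$ and $|\bar W'|\ls\omega\ls1/\eps$. Given $\gamma>0$, let $|\cdot|_t$ be the norm in $L^2(e^{-2\gamma t}dt)$ and $\|\cdot\|$ the norm in $L^2(e^{-2\gamma t}dt\,dx)$. Let $W(t,x)$ and $\sigma(t)$ satisfy
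\begin{equation}\label{coef}
|W-\bar W|+|\sigma-1|\le\delta',\quad|W_t|+|\sigma_t|\le\delta'\gamma,\quad|(W-\bar W)_x|\le\delta'(\gamma+\omega),
\end{equation}
and put $A=dF(W)/\sigma-s$. We consider compactly supported $w\in H^1$, and $\chi(t)$, with
\begin{equation}\label{lin}
\begin{gathered}
w_t+Y_x=\bar Ew+s\chi\bar W'+f,\qquad Y=Aw-\eps^{1/2}g,\\
g=\eps^{1/2}(\bar Bw_x+dB(\bar W)[w]\bar W')+g_0 .
\end{gathered}
\end{equation}
Set
\begin{align*}
\sE&=\|(\gamma+\omega)^{1/2}w\|+\eps^{1/2}\|w_x\|+|\chi|_t+\|(\delta'\gamma+\omega)^{-1/2}\bar Ew\|,\\
\sS&=\|(\gamma+\omega)^{-1/2}f\|+\|g_0\|+\big|\eps^{-1}\textstyle\int\ell(x/\eps)w_1\,dx\big|_t .
\end{align*}

\begin{proposition}\label{front}
For each $\eta>0$ there is $\delta'>0$ such that, for all $\eps\le\delta'$ and $\gamma>0$, \eqref{coef} and \eqref{lin} imply $\|\omega^{1/2}w\|\le\eta\sE+\sS/\delta'$.
\end{proposition}

The rest of the section is the proof. If the claim fails, there is a sequence, indexed by $n$, with $\delta'\to0$, $\sE=1$, $\sS\to0$ and $\|\omega^{1/2}w\|\ge\eta$. Then $\eps\gamma$ is bounded, and so $\|g\|+\|(\gamma+\omega)^{1/2}Y\|\ls1$. We show that $\|\omega^{1/2}w\|\to0$.

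\subsection{Frequency cutoffs and traces}

The Laplace transform turns $\pa_t$ into multiplication by $\lambda\in\gamma+i\R$. Let $\zeta$ be a smooth cutoff on $\mathbb C$, equal to $1$ for $|\lambda|\le1$ and $0$ for $|\lambda|\ge2$. Define multipliers
$$P=\zeta(\eps\lambda/h),\qquad Q=\zeta(\lambda/H),\qquad J=(1-Q)/\lambda .$$
Then $|\lambda P|\le2h/\eps$, $|J|\le\min(1/H,1/\gamma)$, and $QP=Q$ for large $n$. The kernel of $\lambda P$ has bounded first moment, so $[\lambda P,a]$ and $\lambda[P,a]$ have norm $\ls\sup|a_t|$.

We use two more parameters, $M$ and $R$. A quantity is \emph{negligible} if its iterated upper limit is zero as $n\to\infty$, $h\to0$, $M\to\infty$, $H\to\infty$, $R\to\infty$, in that order. We keep $o(1)$ for the first limit alone.

By \eqref{lin}, $\lambda w=\eps^{-1/2}f_1+\eps^{1/2}g_x$ with $\|f_1\|\ls1$. Put $m=\min(|\lambda|,1/\eps)$ and pair this with $\eps m^2w/\bar\lambda$. We get $\eps\|mw\|^2\ls\eps^{1/2}\|mw\|+1$. Hence, with $V=PY$,
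\begin{equation}\label{freq}
\|(1-P)w\|\ls\eps^{1/2}/h,\qquad\eps^{1/2}\big(\|Pw_t\|+\|V_t\|+\|V_x\|\big)\ls1 .
\end{equation}
On $\mathcal O=\{|x|\ge M\eps\}$, with $M$ large, $A$ is invertible and
\begin{equation}\label{Veq}
V_x+(A^{-1}V)_t=-\eps^{1/2}\pa_tP(A^{-1}g)+P(\bar Ew+s\chi\bar W'+f)+\pa_t[A^{-1},P]Y .
\end{equation}
Pair this with $S(W)V$ and integrate in $x$ from $\pm\infty$. Every term is bounded, by \eqref{freq} and $\sE=1$. Thus, uniformly in all parameters,
\begin{equation}\label{Tnorm}
\|V\|_{\mathcal T}:=\sup_{\mathcal O}|V|_t+\gamma^{1/2}\|V\|_{\mathcal O}+\eps^{1/2}\|\nabla_{t,x}V\|_{\mathcal O}\ls1 .
\end{equation}

Write $f\equiv0$ if the pairing of $f$ with functions that vanish on $\pa\mathcal O$ and are bounded in $\mathcal T$ is uniformly negligible. This holds for $f_1$, $(\gamma+\omega)^{1/2}f_2$ and $\eps^{1/2}\nabla_{t,x}f_3$ whenever $\int|f_1|_t\,dx$, $\|f_2\|$ and $\|f_3\|$ are negligible. It also holds for $(\delta'\gamma+\omega)^{1/2}f_4$ if $\|f_4\|\ls1$ and $f_4$ is supported on a set where $\int\omega$ is negligible. We say that $V$ is negligible \emph{on a set} if the averages $\eps^{-1}\int_I|V|_t^2\,dx$ over its subintervals $I$ of length $\eps$ are uniformly negligible.

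\subsection{Decoupling of modes outside the layer}

On $\mathcal O$ we have $\eps\omega\ls M^{-4}+\eps$. So \eqref{lin} gives, up to errors negligible in $\|\cdot\|_{\mathcal O}$,
\begin{equation}\label{approx}
\begin{gathered}
\eps^{1/2}V_x\approx-\eps^{1/2}Pw_t\approx-\eps^{1/2}\bar A^{-1}V_t,\qquad
\eps^{1/2}V_x\approx\eps^{1/2}\bar APw_x-\eps Pg_x,\\
P(A^{-1}g)\approx\eps^{1/2}\bar A^{-1}\bar BPw_x .
\end{gathered}
\end{equation}
Hence $P(A^{-1}g)\approx-\eps^{1/2}\mathcal DV_t+\eps\bar A^{-1}\bar B\bar A^{-1}Pg_x$, where $\mathcal D=\bar A^{-1}\bar B\bar A^{-2}$. The second term contributes $\equiv0$ to \eqref{Veq}, because $\|\eps\pa_tPg\|\ls h$.

Let $b_j$ and $\pi_j$ be the three distinct eigenvalues of $A^{-1}$ and their projections, and let $\mathcal L_j\upsilon=\upsilon_x+(b_j\upsilon)_t$. Let $\zeta_R$ be a cutoff, smooth on $x\le0$, equal to $1$ on $[-R,0]$ and zero outside $[-2R,0]$. On $[-2R,-M\eps]$ we may replace coefficients by their ZND values, and $Pw$ by $(A^0)^{-1}V$. This is justified by (P2), \eqref{Tnorm} and dominated convergence. On $x\le-R$ the integral of $\omega$ is negligible. On $x\ge M\eps$ we have $\bar E=0$, and the integral of $|\bar W'|$ is negligible. Therefore
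\begin{gather*}
\mathcal L_j(\pi_jV)\equiv\eps\bar\pi_j\mathcal DV_{tt}+C_jV+c_jP\chi,\\
C_j=\zeta_R\big(\pi_j^0E^0(A^0)^{-1}+(\pi_j^0)'\big),\qquad c_j=s\zeta_R\pi_j^0(W^0)' .
\end{gather*}

We remove the coupling between modes by setting
\begin{gather*}
V_j=\pi_jV+\eps T_jV_t+\tilde T_jJV-\frac{c_j}{b_j^0}JP\chi,\\
T_j=\sum_{i\ne j}\frac{\bar\pi_j\mathcal D\bar\pi_i}{\bar b_i-\bar b_j},\qquad
\tilde T_j=\sum_{i\ne j}\frac{C_j\pi_i^0}{b_i^0-b_j^0}.
\end{gather*}
The three correctors are negligible in $\mathcal T$. The first is $O(h)$, and the others are $O(C_RH^{-1/2})+o(1)$. By \eqref{approx},
$$\mathcal L_j(\eps T_jV_t)\equiv\eps T_j(\bar b_j-\bar A^{-1})V_{tt}=-\eps\bar\pi_j\mathcal D(1-\bar\pi_j)V_{tt}.$$
Since $JV_x=-(1-Q)Pw+JP(\bar Ew+s\chi\bar W'+f)$, we also have
$$\mathcal L_j(\tilde T_jJV)\equiv-C_j(1-\pi_j^0)(1-Q)V,\qquad
\mathcal L_j\Big(\frac{c_j}{b_j^0}JP\chi\Big)\equiv c_j(1-Q)P\chi .$$
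Altogether,
\begin{equation}\label{Vj}
\mathcal L_jV_j\equiv\eps\bar b_j^3\bar\pi_j\bar B\bar\pi_j\pa_t^2V_j+C_j\pi_j^0V_j+\big[C_j(1-\pi_j^0)QV+c_jQ\chi\big].
\end{equation}

Pair \eqref{Vj} with $\bar SV_j$. The matrix $\bar S\bar\pi_j\bar B\bar\pi_j$ is symmetric and nonnegative. Also $\Re\lambda^2\le\gamma^2$, and $\eps\gamma^2\le2h\gamma$ unless $P=0$. So, up to negligible errors, the time derivative and the viscous term both make $\langle\bar SV_j,V_j\rangle_t$ decrease in the direction of propagation $\operatorname{sgn}b_j$. Multiply by a Gronwall factor for $|\bar S'|+|C_j\pi_j^0|$ and by cutoffs that are linear on intervals of length $\eps$. This gives the following rule.

\medskip\noindent
$(*)$ \emph{Suppose the bracket in \eqref{Vj} is $\equiv0$ on an interval over which $\int|C_j\pi_j^0|$ is bounded independently of the parameters. If $\pi_jV$ is negligible at the end where the mode enters, it is negligible on the whole interval.}

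\medskip
The incoming modes enter at $\pm\infty$, where $V=0$. On $x\ge M\eps$ and on $x\le-2R$ we have $C_j=c_j=0$. Hence
\begin{equation}\label{far}
V\text{ is negligible on }x\ge M\eps,\qquad\pi_+V\text{ is negligible on }x\le-2R .
\end{equation}

\subsection{The reaction zone}

\emph{Bounded frequencies.} Fix $H$. We may assume $\gamma\le2H$, since otherwise $Q=0$. The function $Y^\flat=QY-sQ\chi(\bar W-W_+)$ satisfies $Y^\flat_x=(\bar E-\lambda)Qw+Qf$. Its variation over $|x|\le(M+1)\eps$ is therefore $o(1)$. It does not depend on $M$ or $h$, so \eqref{far} gives $|Y^\flat(0)|_t\to0$. On each interval $[-R_1,0]$,
$$Y^\flat_x=(E^0-\lambda)(A^0)^{-1}\big(Y^\flat+sQ\chi(W^0-W_+)\big)+o(1)\quad\text{in }L^1(dx;|\cdot|_t).$$
By Gronwall's inequality, $QY=sQ\chi\,Y^0+o(1)$, in $L^1(-R_1,0)$ and uniformly on $[-R_1,-1]$. Evaluate near $x=-2R$ and use \eqref{far} and Lemma \ref{lop}. We obtain $|Q\chi|_t\to0$, and then $\int_{-R_1}^0|QY|_t\,dx\to0$ for all $H$ and $R_1$. Thus the bracket in \eqref{Vj} is $\equiv0$ everywhere.

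\emph{All frequencies below $h/\eps$.} The incoming eigenvector has no $z$-component, so $C_j\pi_j^0=O(e^{\theta x})$ for this mode. By $(*)$, $\pi_+V$ is negligible on $x\le-M\eps$. For $|x|,|x'|\le(M+1)\eps$, integration of \eqref{lin} gives
\begin{equation}\label{jump}
V(x')-V(x)=sP\chi\,(\bar W(x')-\bar W(x))+O(C_Mh)+o(1).
\end{equation}
Take $x\le-M\eps$ and $x'\ge M\eps$, and apply $\pi_+(W_*)$. By Lemma \ref{RH}, $|P\chi|_t$ is negligible. By \eqref{jump} again, $V$ is negligible on $|x|\le(M+1)\eps$. Now $(*)$ applies to the outgoing modes, and $V$ is negligible on $[-R_1,-M\eps]$ for each fixed $R_1$.

On $\mathcal O$ we have $\|\jx^{-2}(w-\bar A^{-1}V)\|=o(1)$ by \eqref{freq}, and $|V|_t$ is bounded. The set $|x|\le M\eps$ contributes $O(C_M\eps^{1/2})$ to $\|w\|$. Hence $\|\jx^{-2}w\|\to0$.

\subsection{The viscous layer}

Use the variables $x/\eps$ and $\eps\lambda$. On bounded intervals, \eqref{lin} becomes the equation of Lemma \ref{layer}(i) with $f,g=o(1)$. The norms of $w'$ and $\chi$ are bounded, and $\int\ell w_1=o(1)$. By Plancherel's theorem and Lemma \ref{layer}(i), $(1-P)w=o(1)$ in $L^2_{loc}$ for each $h$. On bounded intervals $\hat YPw=V+o(1)$ is negligible, so Lemma \ref{layer}(ii) shows that $Pw$ is negligible in $L^2_{loc}$. Thus $w\to0$ in $L^2_{loc}$. As $w'$ is bounded in $L^2$, we have $|w|_t\ls\langle x/\eps\rangle^{1/2}$, which controls the tail of the weight $\langle x/\eps\rangle^{-4}$. So $\|\omega^{1/2}w\|\to0$, and Proposition \ref{front} is proved.\qed

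\section{The perturbation equations}

\subsection{Front coordinates}

By reflection and the standard theory \cite{Ka}, there is a smooth local solution. It tends to $U_+$ faster than any power of $y$, and it continues as long as it is Lipschitz with $\tau,e$ bounded away from $0$ and $\infty$. Define $\psi$, by the implicit function theorem, through
\begin{equation}\label{phase}
\int\ell\big((y-\psi)/\eps\big)\big(\tau-\bar\tau^\eps(y-\psi)\big)\,dy=0 .
\end{equation}
Use $t=\psi/s\ge T_0:=L/s$ as time. Then $\pa_\st=\sigma(t)\pa_t$, and the front is exactly at $y=st$. Put
\begin{gather*}
x=y-st,\qquad\xi=y/t,\qquad\chi=\sigma-1,\qquad\Omega=1/t+\omega,\\
\bar U=U_-+\zeta_0(y)(\bar U^\eps(x)-U_-),\qquad v=U-\bar U,\qquad Z=t\pa_t+y\pa_y .
\end{gather*}
We have $Zx=x$, $Z\xi=0$ and $(Z+1)\pa=\pa Z$ for $\pa=\pa_t,\pa_y$. Also $|Z^j\Omega|\ls\Omega\ls1/\eps$, $|Z^{j+1}\bar U|\ls\jx^{-2}$ and $|Z^j\nabla\bar U|\ls\omega$. The last two bounds hold with any power of $\jx$ to spare.

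Let $K$ be a large integer, to be fixed later. We extend $v$ to $t<T_0$ by its Taylor polynomial of degree $K+4$ in $t$ at fixed $x$, cut off so as to vanish for $t\le T_0-1/(2s)$. We extend $\chi$ by zero. The Taylor coefficients vanish on $|x|<\eps$. They are bounded uniformly in $\eps$, because $|\pa^j\bar U^\eps|\ls1+|x|^{-j}$ while $v_0$ vanishes to order $N$ at $x=0$.

For $N$ large and $\theta_0$ small, $\bar U$ and the extended $U$ solve \eqref{rNS} up to residuals supported in $1/2\le y\le2L$, $|x|\ge\eps$. These are $O(\delta_0t^{-K-30})$, together with their derivatives of order at most $K+2$. We do not display them; they account for the terms $\delta_0$ below. For $t\ge T_0$, $U$ is an exact solution.

\subsection{The bootstrap}

Define
$$\bg=\Big(v,\ (\eps/\Omega)^{1/2}v_y,\ 1_{x<0}\frac{v_4}{\Omega},\ 1_{x<0}\frac{\eps^{1/2}\pa_yv_4}{\Omega}\Big),\qquad
\bh=\frac1\Omega\big(v_t,\ \xi v_y,\ \pa_yv_2\big),$$
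$$\sN(t)^2=\frac1t\int_{t/2}^t\sum_{j\le3}\Big(\int\Omega|Z^j(\bg,\bh)|^2dy+|Z^j\chi|^2\Big)dt' .$$
We assume, for $t\le T$,
\begin{equation}\label{boot}
|\bg|+|\bh|+|Zv|+|\chi|+|Z\chi|\le\delta,\qquad\sN(t)\le a(t):=\delta_1(t/T_0)^{-\beta},
\end{equation}
where $\delta_1=C_1\delta_0$, $C_1\ge1$. The constants $\beta$, $\alpha$ (introduced below), $K$, $\delta$, $C_1$ are chosen in this order. Then $\delta_*$ and $\eps_*$ are taken so small that $\delta_1\le\delta^4$, $T_0\ge\delta^{-4}$ and $\eps\le\delta$. From now on, constants in $\ls$ may depend on $\alpha$ and $K$, but not on $\eps,T,T_0,\delta,C_1$. Constants called $C_0$ do not depend on $\alpha$ or $K$ either.

Let $f^*(t,y)=\sup_{1/2\le r\le1}|f(rt,ry)|$. Sobolev's inequality along the orbits of $Z$ gives
\begin{equation}\label{star}
\int\Omega|(Z^j\bg,Z^j\bh)^*|^2dy+|Z^j\chi|^2\ls a(t)^2\qquad(j\le2).
\end{equation}

For a large $\alpha$ put
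$$\Phi=T_0^{\alpha-1/2}\Big(\frac1t-\frac1T\Big)^\alpha,\qquad\gamma=-\frac{\Phi'}{\Phi}=\frac\alpha t+\frac\alpha{T-t}.$$
From now on $\|\cdot\|$ is the norm in $L^2(\Phi^2dy\,dt)$ over $t<T$, or in $L^2(\Phi^2dt)$ for functions of $t$. For $0\le k\le K$ put
\begin{gather*}
\cN_k=\sum_{j\le k}\big(\|\Omega^{1/2}Z^j\bg\|+\|\gamma^{1/2}Z^jv\|+\|Z^j\chi\|\big)+\sum_{j<k}\|\Omega^{1/2}Z^j\bh\|,\\
\varrho_k=\delta\cN_k+\cN_{k-1}+\delta_0,\qquad\cN_{-1}=0 .
\end{gather*}
With $k$ fixed, $\cR$ denotes any function with $\|\cR\|\ls\varrho_k$.

\begin{lemma}\label{prod}
Let $\mathcal P=\prod Z^{j_i}f_i$ have at least two factors. Suppose either that the $f_i$ are among the entries of $\bg,\chi$ and $\sum j_i\le k$, or that they are among those of $\bg,\chi,\bh,Zv,Z\chi$ and $\sum j_i\le k-1$. Then $\Omega^{1/2}\mathcal P=\cR$, unless all factors are derivatives of $\chi$, in which case $\omega^{1/2}\mathcal P=\cR$. If only $v$ and $Zv$ occur, then also $\gamma^{1/2}\mathcal P=\cR$.
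\end{lemma}

\begin{proof}
Let $n=\sum j_i$, and let $M_i$ be the maximal function of $\sum_{j\le n}|Z^jf_i|$ over the backward orbit segment. Taylor's formula gives the pointwise inequality $|Z^jf_i|\ls(f_i^*)^{1-j/n}M_i^{j/n}$, as in \cite{MS}. So $|\mathcal P|\ls\sum_iM_i\prod_{l\ne i}f_l^*$. The weights $\Phi^2\Omega$ and $\Phi^2\gamma$ at a point are bounded by a constant times their values on the backward segment. Hence the maximal function is bounded in the weighted spaces. Bound the $f_l^*$ by $\delta$. When $f_i$ is $\chi$ or $Z\chi$, use \eqref{star} for one other factor, or use $\int\omega\ls1$.
\end{proof}

\subsection{Normal derivatives}

Put $(\fm,\fq,\fz)=(u_y/\tau,e_y/\tau,z_y/\tau^2)$, $\Pi=p-\eps\mu\fm$ and $\varsigma=\sigma\xi$. Since $\pa_t=Z/t-\xi\pa_y$, the equations take the form
\begin{equation}\label{ode}
\begin{aligned}
\varsigma\tau_y&=\sigma Z\tau/t-\tau\fm,\\
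\eps\mu\varsigma\fm_y&=(p-\varsigma^2\tau)\fm+\Gamma\varsigma\fq+\sigma(\varsigma Zu-pZ\tau/\tau)/t,\\
\eps\kappa\fq_y&=\Pi\tau\fm-\varsigma\tau\fq+\sigma Ze/t-q\phi z,\\
\eps d\fz_y&=-\varsigma\tau^2\fz+\sigma Zz/t+\phi z .
\end{aligned}
\end{equation}

\begin{lemma}\label{normal}
At each time,
\begin{equation}\label{n1}
|\Omega^{1/2}\bh|_{L^2}\ls|\Omega^{1/2}(\bg,Zv)|_{L^2}+|\chi|+\delta_0t^{-3},
\end{equation}
\begin{equation}\label{n2}
\sup\big(|\bh|+(\eps/\Omega)^{1/2}|\pa_y(v_2,v_3,v_4)|\big)\ls\sup\big(|v|+|Zv|+1_{x<0}|v_4|/\Omega\big)+a .
\end{equation}
For $1\le k\le K$,
\begin{equation}\label{n3}
\|\Omega^{1/2}Z^{k-1}\bh\|\ls\|t^{-1/2}Z^kv\|+\varrho_k,\qquad\jx^{-2}\Omega^{1/2}Z^{k-1}\bh=\cR .
\end{equation}
\end{lemma}

\begin{proof}
Subtract from \eqref{ode} the same equations for $\bar U$. The difference $X$ of the vectors $(\fm,\fq,\fz)$ solves \eqref{Xsys} of the Appendix, with
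$$|f|\ls|Zv|/t+\omega(|v|+|\chi|)+1_{x<0}|v_4|+\eps\Omega|X_1| .$$
The last term is absorbed outside $|x|\le M\eps$, for $M$ large. On $|x|\le M\eps$ we have $\Omega\sim1/\eps$, so $|X|\ls\Omega|\bg|$. There the ODE also gives $\sup|X|\ls\eps^{-1/2}|X|_{L^2}+\sup|f|$. Apply Lemma \ref{odelem}. Then recover $\xi\pa_yv_1$ from the first line of \eqref{ode}, and $v_t$ from $v_t=Zv/t-\xi v_y$. This proves \eqref{n1} and \eqref{n2}.

For \eqref{n3}, apply $Z^{k-1}$ first. By Lemma \ref{prod}, $(Z-1)^{k-1}X$ solves \eqref{Xsys} with $f=O(|Z^kv|/t)+\Omega^{1/2}\cR$. The contribution of the layer is bounded by $\cN_{k-1}+\delta\cN_k$. Use Lemma \ref{odelem} with the weights $\Omega^{-1/2}$ and $\jx^{-2}\Omega^{-1/2}$. For the second, note that $\jx^{-2}(t\Omega)^{-1}\le t^{-1/2}\ls\delta$.
\end{proof}

For a smooth function $G$ we now have the chain rule
\begin{equation}\label{chain}
\begin{gathered}
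Z^k(G(U)-G(\bar U))=dG(U)Z^kv+\cC,\\
(\gamma+\Omega)^{1/2}\cC,\quad\eps^{1/2}\cC_y,\quad\Omega^{-1/2}(\cC_t,\xi\cC_y)\ =\cR .
\end{gathered}
\end{equation}
Indeed, each term in these expressions is of one of three kinds. It is a product covered by Lemma \ref{prod}, or it is linear and of lower order, or it is $Z\bar U$ times a first derivative of $Z^{k-1}v$. For the last kind use the second part of \eqref{n3}. For $k=0$, $\cC$ is quadratic in $v$ and the claim is immediate.

\section{High-order bounds}

For $T\ge T_0$ define
$$[f]^2=\frac1T\int_{T/8}^T(1-t/T)^{2\alpha}\int\Omega|f|^2dy\,dt,$$
omitting $\int\Omega\,dy$ for functions of $t$.

\begin{proposition}\label{high}
There is $\alpha$ such that for every $K$, if $\delta$ is small enough, \eqref{boot} implies
\begin{gather}
\sum_{j<K}\big([Z^j\bg]+[Z^j\bh]+[Z^j\chi]\big)\ls\delta_0(T/T_0)^\alpha,\label{top}\\
[\bg]+[\chi]\ls\sup_{T/16\le t\le T}t^{-1/2}|v(t)|_{L^2}+\delta_1/T .\label{bottom}
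\end{gather}
\end{proposition}

Fix $k\le K$ and write $w=Z^kv=(\tau',u',e',z')$, $\chi'=Z^k\chi$ and $\Lambda=\|\omega^{1/2}w\|$. Let $\varpi=(1/t+\langle\min(x,0)\rangle^{-4})^{-1}$. This is comparable to $1/\Omega$ for $x<-1$ and to $1$ for $x>-1$. Put
$$\sE_k=\|(\gamma+\omega)^{1/2}w\|+\eps^{1/2}\|w_y\|+\|\chi'\|+\|1_{x<0}\varpi^{1/2}z'\|+\|(\eps\varpi)^{1/2}z'_y\| .$$

\subsection{Energy estimates}

We first show that
\begin{equation}\label{energy}
\sE_k\le C_0\Lambda+C\varrho_k .
\end{equation}

\emph{The front speed.} Testing the mass equation with $\ell(x/\eps)$ and using \eqref{phase} gives
$$s\sigma=-\frac{\int\ell'(x/\eps)u\,dx}{\int\ell'(x/\eps)\tau\,dx}.$$
At fixed $x$ we have $t\pa_t=Z-x\pa_x$, and $x\pa_x$ may be moved onto the test function. Thus $(t\pa_t)^k$ of such an average of $v$ is the average of $Z^kv$ plus averages of lower order. With the argument of Lemma \ref{prod} this gives
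\begin{equation}\label{speed}
\|\chi'\|\le C_0\Lambda+C\varrho_k,\qquad\Big\|\eps^{-1}\int\ell(x/\eps)\tau'dx\Big\|\ls\varrho_k .
\end{equation}

\emph{The differentiated equations.} Let $p'=Z^k(p-\bar p)$, and define $\tau^\sharp$ by $p'=-p\tau^\sharp/\tau+pe'/e$. By \eqref{chain}, $\tau^\sharp-\tau'$ has the properties of $\cC$. Apply $(Z+1)^k$ to the difference of the equations for $U$ and $\bar U$. Lemma \ref{prod}, \eqref{n3} and \eqref{chain} give
\begin{equation}\label{diff}
\begin{aligned}
\sigma\tau^\sharp_t-u'_y&=f_1,\\
\sigma u'_t+p'_y&=(\eps\mu u'_y/\tau+g_2)_y+f_2,\\
\sigma e'_t+pu'_y&=(\eps\kappa e'_y/\tau+g_3)_y+q\phi z'+f_3,\\
\sigma z'_t+\phi z'&=(\eps dz'_y/\tau^2+g_4)_y+f_4 .
\end{aligned}
\end{equation}
Here
$$|f_i|\le C_0\omega(|w|+|\chi'|)+\Omega^{1/2}\cR,\qquad|g_i|\le C_0\eps\omega|w|+\eps^{1/2}\cR,$$
except that $f_3$ also contains $C_0\eps\omega|w_y|$, from viscous heating. On $x<-1$, the last entry of $\bg$ shows that $\cR$ may be replaced by $\Omega^{1/2}\cR$ in the bound for $g_4$. At $y=0$, $u'$ and the full fluxes in the last two equations vanish.

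\emph{The reactant.} Multiply the last equation by $\Phi^2\varpi z'$. We have $\phi\ge\phi_0>0$ on $x\le-1$, and $|\nabla\varpi|\ls\varpi(1/t+1_{x<0}\jx^{-1})$. Derivatives of $\varpi$ are therefore absorbed by $\gamma$, by the damping where $-x$ is large, and by $\Lambda$ elsewhere. This bounds the last two terms of $\sE_k$, and $\|\gamma^{1/2}z'\|$, by $C_0\Lambda+C\varrho_k$.

\emph{The gas.} Multiply the first three equations by $\Phi^2(p\tau^\sharp/\tau,\,u',\,e'/e)$. The first-order terms add up to $\Phi^2(p'u')_y$ and drop out. Derivatives of the multiplier obey $|U_t|+\eps|e_y|^2\le C_0(\omega+\delta/t)$. The reaction term is at most $C_0\|\Omega^{1/2}w\|\,(\|1_{x<0}\varpi^{1/2}z'\|+\Lambda)$. Since $\gamma\ge\alpha/t$, for large $\alpha$ we get
$$\|\gamma^{1/2}w\|+\eps^{1/2}\|(u',e')_y\|\le C_0\Lambda+C\varrho_k .$$

\emph{The volume gradient.} With $\rho=\log\tau$ we have the identity $(\eps\mu\rho_y-u)_t=p_y/\sigma$, and $p_y=-p\rho_y+\Gamma e_y/\tau$. So $b=Z^k(\rho-\bar\rho)_y$ satisfies
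$$(\eps\mu b-u')_t+pb/\sigma=O\big(|e'_y|+\omega|w|+\omega|\chi'|\big)+\eps^{-1/2}\cR .$$
Multiply by $\eps\Phi^2b$. Because $b_t=\pa_yZ^k(\rho_t-\bar\rho_t)$, integration by parts gives
$$\iint\eps\Phi^2bu'_t=\iint\eps\Phi^2u'_yZ^k(\rho_t-\bar\rho_t)+2\iint\eps\gamma\Phi^2bu' .$$
Since $\rho_t=u_y/(\sigma\tau)$, the first integral is at most $(C_0\Lambda+C\varrho_k)^2$. The second is bounded by $\frac\mu2\|\gamma^{1/2}\eps b\|^2+C_0\|\gamma^{1/2}u'\|^2$, and the first of these terms is absorbed on the left. This bounds $\eps^{1/2}\|b\|$, hence $\eps^{1/2}\|\tau'_y\|$, and proves \eqref{energy}.

\subsection{Application of the front estimate}

Apply $(Z+1)^k$ to the conservation form \eqref{cons}, divide by $\sigma$, and pass to the variables $(t,x)$. On $|x|\le st/2$, the pair $\tilde w=Z^k(W-\bar W)$, $\chi'$ solves \eqref{lin} with $f=\Omega^{1/2}\cR$ and $g_0=\cR$. The error in replacing $B(W)$ and $E(W)$ by $\bar B$ and $\bar E$ is of this form, by \eqref{boot}. By \eqref{chain}, the norms of $\tilde w$ and $w$ are equivalent up to $C\varrho_k$.

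In this region $|v_x|\ls\delta\Omega$ and $|x|\Omega\ls1$. So the time derivative at fixed $x$, which is $(Zv-xv_x)/t$, is $O(\delta/t)$. Thus \eqref{coef} holds if $\delta$ is small compared with $\delta'$. It continues to hold if $W-\bar W$ is cut off at $|x|\sim st/2$ and the coefficients are extended as constants in $t$ outside a given time interval.

Take a partition $\sum\zeta_n^2=1$ at unit scale in the variable $\alpha^{-1/2}\log\Phi$. We have $|\gamma'|\le\gamma^2/\alpha$, and the support of $\zeta_n$ has length $O(\alpha^{1/2}/\gamma)$. On that support, $\gamma$ is comparable to a constant $\gamma_n$, and $\Phi$ to a multiple of $e^{-\gamma_nt}$, with absolute constants. Also $|\zeta_n'|\le C_0\gamma\alpha^{-1/2}$.

Apply Proposition \ref{front} to $\zeta_n(t)\zeta(x/t)\tilde w$ and $\zeta_n\chi'$, where $\zeta$ cuts off between $|x|=st/4$ and $|x|=st/3$. Sum the squares over $n$. The commutators with the cutoffs contribute at most $C_0\alpha^{-1/2}\sE_k+C\varrho_k$ to $\sS$. The phase term is bounded by \eqref{speed}. If $\alpha\delta'\ge1$, the last term of $\sE$ is at most $C_0\sE_k+C\varrho_k$. On $|x|\ge st/4$ the weight $\omega$ is at most $\delta^2/t$. Hence
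$$\Lambda\le C_0\big(\eta+\alpha^{-1/2}/\delta'\big)\sE_k+C\varrho_k .$$
Choose $\eta$, which fixes $\delta'$, and then $\alpha$, so that this and \eqref{energy} give $\sE_k\ls\varrho_k$. \emph{These choices do not depend on $K$.}

By \eqref{n3}, $\cN_k\ls\sE_k+\varrho_k\ls\delta\cN_k+\cN_{k-1}+\delta_0$. For small $\delta$, induction on $k$ gives $\cN_K\ls\delta_0$. This implies \eqref{top}.

For \eqref{bottom}, take $k=0$. All remainder estimates then hold at each fixed time. We may therefore multiply $\Phi$ by a cutoff that vanishes for $t\le T/16$ and equals $1$ for $t\ge T/8$. Its derivative is $O(1/t)$. By Young's inequality and $\varpi\le t$, the new terms are bounded by a small multiple of $\sE_0$ and by the norms of $t^{-1/2}v$ and $t^{-1}\eps^{1/2}v_y$ over $[T/16,T]$. The last of these is controlled by \eqref{star}. This proves Proposition \ref{high}.\qed

\section{Pointwise bounds}

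\begin{proposition}\label{point}
Under \eqref{boot}, $|v|\ls\delta_1$ and $|\bg|+|\bh|+|Zv|+|\chi|+|Z\chi|\ls\delta^2$.
\end{proposition}

For $t\le T_0$ this is clear from the construction, so let $t\ge T_0$.

\subsection{Sobolev bounds and the reactant}

On $\xi\ge s/8$ use $|f|^2\ls\int(\Omega|f|^2+\Omega^{-1}|f_y|^2)$. On $\xi\le s/2$ use
$$y|f|^2\ls|f|_{L^2}^2+|f|_{L^2}|yf_y|_{L^2},\qquad|f|^2\ls t^{-1}|f|_{L^2}^2+|f|_{L^2}|f_y|_{L^2}.$$
With \eqref{star} and $\Pi_y=-\sigma u_t$, these give, for $j\le2$,
\begin{equation}\label{sob}
|Z^jv|\ls a\Big(1+\frac t{y+\sqrt\eps}\Big)^{1/2},\qquad|v_2|\ls a,\qquad|Z^j(\Pi-p_-)|\ls a\ \text{ on }\xi\le s/2 .
\end{equation}

Let $b_0(x)=e^{-\theta|x|}+\delta_0\jx^{-20}$. The function
$$\big(b_0(y-st)+b_0(y+st)\big)\Big(\frac{y^2+M\eps}{1+y^2}\Big)^{1/2}$$
is even in $y$. For $\theta$ small and $M,R$ large it is a supersolution of the $z$-equation on $x\le-R$. Indeed, since $\eps^{1/2}|\tau_y|\ls1$ there, all terms with derivatives are dominated by the damping $\phi\ge\phi_0$. The initial value of $z$ vanishes for $y\le1$. So the maximum principle gives
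\begin{equation}\label{zb}
|z|\ls\jx^{-20}\ \ (x<0),\qquad|z|\ls\delta_0t^{-20}\min(1,y+\sqrt\eps)\ \ (\xi\le s/2).
\end{equation}
Along orbits, $|Zz|^2\ls z^*(z^*+(Z^2z)^*)$. With \eqref{sob}, this gives $|Zz|\ls\delta_1t^{-9}$ on $\xi\le s/2$. The last line of \eqref{ode} and the kernel bound \eqref{kernel} then give $\eps^{1/2}|z_y|\ls\delta_1t^{-8}$ there. Finally, \eqref{sob} and \eqref{zb} give $1_{x<0}|v_4|/\Omega\ls\delta_1^{1/2}$.

\subsection{The piston zone}

On $\xi\le s/2$ we have $\Omega\sim1/t$, and $\bar U-U_-$ is of the size of the residuals. The energy equation is $\sigma e_t+\sigma\Pi\tau_t=\eps\kappa\fq_y+q\phi z$. Inserting $\Pi\tau=\Gamma e-\eps\mu u_y$, we obtain
\begin{gather*}
e_t-\eps(\nu e_y)_y=\eps\pa_yh_0+g_0,\\
\nu=\frac{\kappa}{(1+\Gamma)\sigma\tau},\qquad h_0=\frac{\mu u_t}{1+\Gamma},\qquad g_0=\frac{\tau\Pi_t+q\phi z/\sigma}{1+\Gamma}.
\end{gather*}
Here $\Pi_t=(Z\Pi+\sigma\xi Zu)/t-\sigma\xi^2u_y$. By \eqref{star}, \eqref{sob} and the bounds on $z$,
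$$|(h_0,Zh_0)|_{L^2}\ls at^{-1/2},\qquad|g_0|+|Zg_0|\ls\big(a+\xi^2(|\bh|+|Z\bh|)\big)/t .$$

Apply Lemma \ref{heat} to the even extension of $\zeta(\xi)(e-e_-)$, where $\zeta$ cuts off between $s/4$ and $s/3$. The hypotheses on $\nu$ follow from \eqref{boot}. Let $G$ be the heat kernel in that lemma. The sources, including those created by the cutoff, are of four types.

(a) If $|h_0(t')|_{L^2}\ls\delta_1t'^{-1/2}$, the contribution is $\ls\delta_1\eps^{1/4}\int^t(t-t')^{-3/4}t'^{-1/2}dt'\ls\delta_1$.

(b) If $|h_0|\le b(\eps t')^{-1/2}$, it is $\ls b\int^t((t-t')t')^{-1/2}dt'\ls b$. The cutoff produces such a term, with $b\ls\delta_1$.

(c) If $|g_0|\ls a(t')/t'$, it is $\ls\delta_1$.

(d) Suppose $|g_0|\ls\xi^2(|\bh|+|Z\bh|)/t'$. On a dyadic interval of $t'$, \eqref{star} bounds the bracket by a function of $\xi$ alone, with $L^2(d\xi)$ norm $\ls a$. The heat kernel satisfies $\int_0^\infty G(r,y_0+\xi r)\,dr\le1/|\xi|$. Since $dy'=t'd\xi$, the interval contributes $\ls a$. The sum over intervals is $\ls\delta_1$.

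Hence $|e-e_-|\ls\delta_1$. Next, $\eps|\fq_y|\ls\delta/t$ by the energy equation and \eqref{boot}. Interpolating on intervals of length $(\eps t\delta_1/\delta)^{1/2}$ gives
$$(\eps t)^{1/2}|e_y|\ls(\delta\delta_1)^{1/2}\le\delta^2 .$$
Now $Ze$ solves the same equation with $h_0$ replaced by $Zh_0+(Z\nu-\nu)e_y$ and $g_0$ by $(Z+1)g_0$. The new term is of type (b). So $|Ze|\ls\delta^2$.

The volume satisfies $\eps\mu\sigma\tau_t+\Pi\tau=\Gamma e$. With $\mathcal L=\eps\mu\sigma\pa_t+\Pi$ we get
\begin{gather*}
\mathcal L(\tau-\tau_-)=\Gamma(e-e_-)-\tau_-(\Pi-p_-),\qquad\mathcal L\tau_y=\Gamma e_y+\sigma\tau u_t,\\
\mathcal LZ\tau=\Gamma Ze-\tau Z\Pi+\eps\mu(\sigma-Z\sigma)\tau_t .
\end{gather*}
Integrate these damped equations at fixed $y$, starting from $t=T_0$ or from $\xi=s/4$. This gives $|\tau-\tau_-|\ls\delta_1$ and $|Z\tau|+(\eps t)^{1/2}|\tau_y|\ls\delta^2$ on $\xi\le s/4$.

With \eqref{sob}, we now have $|v|\ls\delta_1$ and $|Zv|\ls\delta^2$ everywhere. Then \eqref{n2} gives $|\bh|\ls\delta^2$. On $\xi\ge s/4$ the entries of $\bg$ that contain $v_y$ are $\ls|\bh|$. On $\xi\le s/4$ they have been bounded above or in \eqref{n2}. The bound for $\chi$ and $Z\chi$ is \eqref{star}. This proves Proposition \ref{point}.\qed

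\section{Decay}

Let $\mathfrak r$ be the constant of Lemma \ref{RH} for $U_-$, and let $\varkappa=(c_-+s)/(c_--s)$. Fix $\beta$ with
$$0<\beta\le1/16,\qquad|\mathfrak r|\varkappa^{2\beta}<1,$$
and put $\bar a(t)=\delta_1(t/T_0)^{-2\beta}$.

\begin{proposition}\label{decay}
Under \eqref{boot}, $t^{-1/2}|v(t)|_{L^2}\ls\bar a(t)$.
\end{proposition}

\subsection{Ahead of the front}

For a constant state $U_0$, and with $\Psi(r)=r-1-\log r$, put
$$\mathcal H=\tfrac12(u-u_0)^2+e_0\Psi(e/e_0)+\Gamma e_0\Psi(\tau/\tau_0).$$
A direct calculation gives
\begin{equation}\label{entropy}
\sigma\mathcal H_t+\big((\Pi-p_0)(u-u_0)-\eps\kappa(1-e_0/e)\fq\big)_y\le(1-e_0/e)q\phi z .
\end{equation}
Take $U_0=U_+$ and add the corresponding inequality for $(z-1)^2/2$. Multiply by an increasing cutoff in $x/\sqrt t$ that switches on between $1$ and $2$. On its support $\phi=0$. The inviscid cutoff terms have a favorable sign, because $|(p-p_+)(u-u_+)|\le(c_++C\delta)\mathcal H$ and $c_++C\delta<\sigma s$. The viscous ones are $\ls t^{-1/2}a^2$, by \eqref{star}. The strip $0<x<2\sqrt t$ is handled by \eqref{sob}. Hence
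\begin{equation}\label{up}
t^{-1}\int_{x>0}|v|^2dy\ls\delta_1^2(t/T_0)^{-1/2}.
\end{equation}

\subsection{Reflections between piston and front}

We have $\sigma\bW_t+\bF_y=0$, where $\bF=(-u,\ \Pi,\ \Pi u-\eps\kappa\fq-\eps qd\fz)$. Put $m=\bW-\bar\bW$, $\tilde\chi=1-1/\sigma$ and
$$V^\pm=\bF/\sigma-\bar\bF-\xi m+\tilde\chi\bF_\pm .$$
Then $tV^\pm_y=-(Z+1)m$. So $V^\pm$ is continuous across the front, with $|\pa_\xi V^\pm|_{L^2(d\xi)}\ls a$.

By \eqref{up}, $V^+$ has norm $\ls\delta_1(t/T_0)^{-1/4}$ in $L^2(s<\xi<s+1)$. Its trace at $\xi=s$ is therefore $\ls\delta_1(t/T_0)^{-1/8}\le\bar a$. Since $\bF_+-\bF_-=s(\bW_+-\bW_-)$, we conclude that
\begin{equation}\label{atfront}
V^-|_{\xi=s}=s\tilde\chi(\bW_--\bW_+)+O(\bar a).
\end{equation}

On $0<\xi<s$ write $V^-=(\mathbf A_--\xi)m+\mathfrak e$. The error $\mathfrak e$ consists of terms quadratic in $(v,\chi)$, and of terms of size $\eps|v_y|$, $|v_4|$ and $\jx^{-2}|(v,\chi)|$. By \eqref{star} and \eqref{sob},
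\begin{equation}\label{err}
\int_0^s\big(\mathfrak e^*+(Z\mathfrak e)^*\big)d\xi+|\mathfrak e|_{L^2(s/4<\xi<s)}\ls a^2+at^{-1/2}\ls\bar a .
\end{equation}

Let $l_\pm=dp\pm c_-du$ and $l_0$ be left eigenvectors of $\mathbf A_-$, with eigenvalues $a_\pm=\pm c_-$ and $a_0=0$. Put $\rho_i=l_iV^-/(a_i-\xi)$, so that $\rho_i=l_im+l_i\mathfrak e/(a_i-\xi)$. Using $t(\pa_t+a_i\pa_y)=Z+(a_i-\xi)t\pa_y$, we find
$$t(\pa_t+a_i\pa_y)\rho_i=\frac{(Z+1)l_i\mathfrak e}{a_i-\xi}.$$
Along a characteristic, $d\xi=(a_i-\xi)\,dt/t$. So by \eqref{err}, $\rho_\pm$ changes by $O(\bar a)$ between piston and front. Likewise $\rho_0$ changes by $O(\bar a)$ between $\xi=s$ and $\xi=s/4$.

At the piston only the second entry of $V^-$ is nonzero, so $\rho_+=\rho_-$ there. At the front, \eqref{atfront} and Lemma \ref{RH} give $\rho_-=\mathfrak r\rho_++O(\bar a)$ and $|\rho_0|\ls|\rho_+|+\bar a$. A round trip multiplies $t$ by $\varkappa$. Thus, at the front,
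$$\rho_+(t)=\mathfrak r\rho_+(t/\varkappa)+O(\bar a(t)).$$
For $t\ls T_0$ we know that $|\rho_\pm|\ls\delta_1$. By the choice of $\beta$, iteration gives $|\rho_+(t)|\ls\bar a(t)$. Hence all $\rho_i$ are $O(\bar a)$ on $s/4\le\xi\le s$. By \eqref{err} and \eqref{zb},
\begin{equation}\label{mid}
t^{-1}\int_{s/4<\xi<s}|v|^2dy\ls\bar a^2 .
\end{equation}

\subsection{Near the piston}

Use \eqref{entropy} with $U_0=U_-$ and a cutoff $\zeta(\xi)$ that switches off between $s/4$ and $s/2$. The flux vanishes at $y=0$. By \eqref{mid}, \eqref{star} and \eqref{zb}, $\frac d{dt}\int\zeta\mathcal H\,dy\ls\bar a^2$. Since $4\beta<1$, this gives $\int\zeta\mathcal H\,dy\ls t\bar a^2$. Together with \eqref{zb}, \eqref{up} and \eqref{mid}, this proves Proposition \ref{decay}.\qed

\section{Stability and convergence to (ZND)}\label{s:end}

\begin{proof}[Proof of Theorem \ref{main}]
Assume \eqref{boot} up to time $T$. By Proposition \ref{point}, the first inequality in \eqref{boot} holds with $\delta/2$ if $\delta$ is small.

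For the second, put $r=T/T_0$. By \eqref{bottom} and Proposition \ref{decay}, $[\bg]+[\chi]\ls\delta_1r^{-2\beta}$. Apply Lemma \ref{interp} in the variable $\log(T/t)$ at fixed $\xi$, with $K-1$ derivatives. The weight $\Omega$ changes by a bounded factor along these orbit segments. Put $\vartheta=(\alpha+3)/(K-1)$. By \eqref{top}, the contributions of $\bg$ and $\chi$ to $\sN$, taken over $[T/4,T]$, are
$$\ls(\delta_1r^{-2\beta})^{1-\vartheta}(\delta_0r^\alpha)^\vartheta .$$
By \eqref{n1}, the same bound holds for the undifferentiated $\bh$. A second application of Lemma \ref{interp} gives
$$\sN(T)\ls\delta_1C_1^{-\vartheta'}r^{-2\beta+(\alpha+2\beta)\vartheta'},\qquad\vartheta'=1-(1-\vartheta)^2 .$$
As $\alpha$ does not depend on $K$, we may fix $K$ so large that $(\alpha+2\beta)\vartheta'\le\beta$. After fixing $\delta$, choose $C_1$ so large that $\sN(T)\le a(T)/2$.

The inequalities \eqref{boot} hold strictly for $t\le T_0$, and for fixed $\eps$ the quantities in them are continuous in $t$. So they hold for as long as the solution exists. They give the bounds needed to continue both $U$ and $\psi$, so the solution is global. Finally $t/T_0\sim1+\st/L$, and \eqref{m1}--\eqref{m2} follow from \eqref{star}, \eqref{sob} and Proposition \ref{point}.
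\end{proof}

\begin{proof}[Proof of Corollary \ref{limit}]
By \eqref{boot}, the $\sigma^\eps$ are equi-Lipschitz, and the $v^\eps$ are locally equi-Lipschitz on $\{y>0,\ x\ne0\}$. The viscous fluxes tend to zero in $L^1_{loc}$. Every sequence $\eps\to0$ thus has a subsequence converging to a weak solution of the ZND piston problem. The limit satisfies \eqref{m1}--\eqref{m2}. It is Lipschitz up to the front from both sides, since $\Omega\to1/t+\jx^{-4}$ for $x\ne0$. It is also Lipschitz up to the piston: on $y<1$ it has $z=0$ and constant entropy, and $u_y$, $p_y$ and $U_t$ are bounded.

Such a solution is unique, by the usual argument \cite{LY}. The difference $(w,\chi)$ of two of them solves a symmetrizable hyperbolic system with Lipschitz coefficients and a source of $L^2$ norm $\ls|w|_{L^2}+|\chi|$. By Lemma \ref{RH}, the jump conditions give $|\chi|+|w(0^-)|\ls|\pi_+w(0^-)|+|w(0^+)|$. Take an $L^2$ energy that gives the incoming modes a large weight at the front and is the standard one at the piston. Gronwall's inequality gives $w=0$ and $\chi=0$.

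So the whole family converges, uniformly on compact subsets of $\{y>0,\ x\ne0\}$. For large $t$, use \eqref{m1}--\eqref{m2} and the uniform convergence $\bar U^\eps\to U^0$ on $|x|\ge r$.
\end{proof}

\appendix
\section{Three auxiliary estimates}

\subsection{The ODE lemma}

At a fixed time, with coefficients satisfying \eqref{boot}, consider on $y>0$ the system
\begin{equation}\label{Xsys}
\begin{aligned}
\eps\mu\varsigma X_1'&=(p-\varsigma^2\tau)X_1+\Gamma\varsigma X_2+(1+\xi)f_1,\\
\eps\kappa X_2'&=p\tau X_1-\varsigma\tau X_2+f_2,\qquad\eps dX_3'=-\varsigma\tau^2X_3+f_3,
\end{aligned}
\end{equation}
with $X_2(0)=X_3(0)=0$ and $X$ rapidly decaying. Put $b=\xi+(\eps/t)^{1/2}$.

\begin{lemma}\label{odelem}
Let $\mathfrak w$ be $\Omega^{-1}$, $\Omega^{-1/2}$ or $\jx^{-2}\Omega^{-1/2}$. For $M$ large and $\eps$ small, in $L^2$ and in $L^\infty$,
$$\big|\mathfrak w\big((1+\xi)X_1,\,bX_2,\,bX_3\big)\big|\ls|\mathfrak wf|+|1_{|x|\le M\eps}\,\mathfrak wX| .$$
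\end{lemma}

\begin{proof}
Fix a small $\xi_0$. Localize to $\xi\le2\xi_0$ and to $\{\xi\ge\xi_0,\ |x|\ge M\eps/2\}$. The commutators are $O(\eps/t)X$ or are supported in $|x|\le M\eps$.

In the second region, use the variable $\eps^{-1}\int\xi\,dy$. The coefficient matrix is bounded and has real eigenvalues. The determinant of its $2\times2$ block is a positive multiple of $\varsigma^2-c^2$, which by (P1) stays away from zero. The matrix and $\log\mathfrak w$ vary slowly when $M$ is large and $\eps$ is small. A slowly varying, uniformly hyperbolic system has an exponential dichotomy \cite{Co}. So the Green kernel decays exponentially, and Schur's test gives the bound.

In the first region $\mathfrak w$ is constant up to a bounded factor, $p-\varsigma^2\tau\ge\theta$, and $|(\varsigma\tau)'|\ls1/t$. The first equation gives $|X_1|\ls|\xi X_2|+|f_1|$. In $L^2$, multiply by $X_1$. In $L^\infty$, evaluate at a maximum, noting that $\varsigma=0$ at $y=0$. Next, $\tilde X=X_2-\mu\varsigma\tau X_1/\kappa$ vanishes at $0$ and solves
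$$\eps\kappa\tilde X'+(1+\Gamma)\varsigma\tau\tilde X=O(\xi^2+\eps/t)X_1+O(|f|).$$
For this equation, and for that of $X_3$, the map from the right side to $b$ times the solution has kernel at most
\begin{equation}\label{kernel}
C\,b(y)\,\eps^{-1}e^{-\theta(y^2-y'^2)/(\eps t)}\,1_{y'<y}.
\end{equation}
Rescaling by $(\eps t)^{1/2}$ shows that its integrals in $y$ and in $y'$ are bounded. So $|bX_2|\ls(\xi_0^2+\eps/t)|X_1|+|f|$, and the estimates close for $\xi_0$ small.
\end{proof}

\subsection{The interpolation lemma}

\begin{lemma}\label{interp}
Let $f(r)$, $0<r<1$, take values in a Hilbert space. Let $r_0<1$, $j+\alpha<K$ and $\vartheta=(j+\alpha)/K$. Then
$$|f^{(j)}|_{L^2(0,r_0)}\ls|r^\alpha f|_{L^2}^{1-\vartheta}\big(|r^\alpha f|_{L^2}+|r^\alpha f^{(K)}|_{L^2}\big)^\vartheta .$$
\end{lemma}

\begin{proof}
Take $\varphi\in C_c^\infty(1,2)$ with integral $1$ and vanishing moments of orders $1,\dots,K-1$. For small $h$ put $f_h(r)=\int f(r+hr')\varphi(r')\,dr'$. This uses only values of $f$ at arguments larger than $h$. Therefore
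$$|f_h^{(j)}|\ls h^{-j-\alpha}|r^\alpha f|,\qquad|(f_h-f_{h/2})^{(j)}|\ls h^{K-j-\alpha}|r^\alpha f^{(K)}| .$$
Sum over dyadic scales and optimize in $h$.
\end{proof}

\subsection{The heat lemma}

\begin{lemma}\label{heat}
Let $f$ be compactly supported in $y$ and solve $f_t-\eps(\nu f_y)_y=\eps\pa_yh_0+g_0$ on $[T_0,T]\times\R$. Suppose that $|\nu-\nu_*|\ls\delta$, $|\nu_t|\ls\delta/t$ and $|\nu_y|\ls\delta(\eps t)^{-1/2}$, with $\nu_*>0$ constant and $\delta$ small. Then
$$\sup|f|\ls\sup|f(T_0)|+\sup_{t,y}\int_{T_0}^t\!\int\big(\eps|G_y||h_0|+G|g_0|\big)dy'dt',$$
where $G=G(t-t',y-y')$ is the heat kernel with constant diffusivity $\eps\nu(t,y)$.
\end{lemma}

\begin{proof}
We freeze the coefficient, as in Levi's method. With $\nu_0=\nu(t,y)$,
$$f_t-\eps\nu_0f_{yy}=\eps((\nu-\nu_0)f)_{yy}-\eps(\nu_yf)_y+\eps\pa_yh_0+g_0 .$$
In Duhamel's formula at $(t,y)$, the first two terms contribute at most $\sup|f|$ times
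$$\eps\iint\big(|G_{yy}||\nu-\nu_0|+|G_y||\nu_y|\big)\ls\delta\int_0^t\big(t^{-1}+((t-t')t')^{-1/2}\big)dt'\ls\delta .$$
Here we used the Lipschitz bounds on $\nu$ for $t'>t/2$, and $|\nu-\nu_0|\ls\delta$ for $t'<t/2$. These terms are absorbed.
\end{proof}

\end{document}
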